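# Ideal Secret Sharing Can Be Exponentially More Efficient Than Linear Secret Sharing

Claude

*Autonomous unpublished manuscript*

**Abstract**—A master node stores a secret on $N$ storage nodes so that prescribed sets of nodes reveal it and all other sets reveal nothing. The rate of such a scheme is at most one, and an access structure is called ideal if rate one is attained. We construct explicit ideal access structures for which every linear scheme, over any finite field and with any block length, has rate at most $2^{-N^{1/2-o(1)}}$. Thus linear codes can lose an exponential factor even when secret sharing needs no storage overhead at all. In the achievable scheme, each way of reading the nodes gets its own hash of a source built from a $p$-group. All the hashes are added together with different shifts, and a small system of linear checks makes the code exactly optimal at a finite length. This turns any scheme based on a $p$-group into an ideal one. The converse is a rank argument for a flow problem modulo a prime power.

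## I. Introduction

Secret sharing [1], [2] keeps data on several storage nodes so that only the intended readers can recover it. The two basic questions are how much storage this takes and which codes attain the minimum.

Khalesi, Mirmohseni and Maddah-Ali [4] answered both questions for distributed multi-user secret sharing [3], where each user reads one fixed set of nodes. The capacity region is cut out by counting bounds, and linear codes achieve it. The region under a stronger privacy condition was found in [5]. The paper [4] ends by asking about straggling nodes. A user who cannot rely on every node must be able to decode from several sets. If these sets are arbitrary, a single message already gives secret sharing for a general access structure. The counting bound of [4] remains valid and says that the rate is at most one. Access structures that attain it are called *ideal* [6]. We ask how well linear codes do when this bound is tight.

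Simonis and Ashikhmin [7] asked in 1998 whether every ideal access structure has an ideal linear scheme, with vector-valued secret and shares. The question is listed as open in [8], and the answer is positive for small alphabets [9]. Nonlinear schemes are known to help when exact optimality is not required [10], and Pitassi and Robere [11] separated linear schemes of different characteristics exponentially. However, a scheme glued from two characteristics only approaches rate one, because no alphabet size is a power of two different primes. Such an access structure need not be ideal [12].

A small example shows where our advantage over fields comes from. Choose $s,\xi_1,\xi_2,\xi_3\in\mathbb Z_4$ uniformly subject to $\xi_1+\xi_2+\xi_3=-s$, and store $s+\xi_j$ on node $j$. The three shares add up to $2s$, which reveals the parity of $s$. In characteristic two this sum would vanish, and in odd characteristic there would be no parity to reveal. We scale this example up until no field can imitate it cheaply. The resulting scheme is not ideal, and it cannot be made ideal while remaining homomorphic, since ideal homomorphic schemes can be linearized [13]. Our main step is a nonlinear conversion that removes all of its storage overhead.

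The conversion uses the matroid obtained by splitting a polymatroid into generic points [14], which Csirmaz [15] used to build almost ideal schemes. Its shifts resemble diagonal layering [16], and its checks are in the spirit of Blanchard's construction of orthogonal arrays of index one [17]. The converse uses the rank method of Razborov and Gál [18], [19], applied to vector-linear schemes as in [20], and follows the lifting approach of [11]. Linear systems over the integers were used against finite fields in [21]. Appendix B adapts the designs of Beame and Riis [22] and the local reasoning used for Tseitin formulas [23]. We prove everything we use from these works.

**Notations:** We write $[n]=\{1,\dots,n\}$. For variables, $X_T=(X_i)_{i\in T}$. For sets, $E_T=\bigcup_{i\in T}E_i$. For subgroups of $G$, $G_T=\bigcap_{i\in T}G_i$ and $G_\emptyset=G$. For a vector $x$, $x(T)=\sum_{i\in T}x_i$. Logarithms are binary unless a base is shown.

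## II. System Model

The system has a master node and $N$ storage nodes. An *access structure* $\Gamma$ is a nonempty, upward closed family of nonempty sets of nodes. The intended user may read any set in $\Gamma$, and any other user may read any set outside $\Gamma$.

**Placement and retrieval phases:** The secret $W$ is uniform on a finite set with at least two elements. Using private randomness, the master node places a share $Y_n$ from a finite alphabet on each node $n$. A user who reads a set $A$ sees $Y_A$.

**Correctness and privacy conditions:** We require

$$H(W\mid Y_A)=0\quad(A\in\Gamma),\qquad H(W\mid Y_A)=H(W)\quad(A\notin\Gamma).$$

**Definition 1.** The *rate* of a scheme is $H(W)/\max_nH(Y_n)$. The *capacity* $C(\Gamma)$ is the supremum of the rates. We call $\Gamma$ *ideal* if some scheme has rate one.

**Definition 2.** A scheme is *linear* if $W$ and all $Y_n$ are linear images, of arbitrary dimensions, of a uniform vector over a finite field. Such schemes are also called multilinear. The supremum of their rates over all finite fields is $C_{\rm lin}(\Gamma)$.

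If $A\in\Gamma$ and $\tilde A\notin\Gamma$, then $H(W)\le\sum_{n\in A\setminus\tilde A}H(Y_n)$. This is the counting bound of [4]. Taking $A$ minimal and $\tilde A$ one node smaller gives $C(\Gamma)\le1$.

## III. Main Results: The Linear Capacity of Ideal Access Structures

**Theorem 1.** *For every sufficiently large $N$ there is an explicit ideal access structure $\Gamma_N$ on $N$ nodes such that every linear scheme for $\Gamma_N$ satisfies*

$$\sum_nH(Y_n)\ \ge\ 2^{\sqrt N/2^{O(\sqrt{\log N})}}\,H(W).$$

*In particular, $C(\Gamma_N)=1$ and $C_{\rm lin}(\Gamma_N)\le2^{-N^{1/2-o(1)}}$.*

The ideal scheme comes from the following general conversion.

**Theorem 2.** *Let $G$ be a finite $p$-group with subgroups $G_0,\dots,G_k$, where $[G:G_0]=p$ and $[G:G_i]\le p^a$ for all $i$. There is an ideal access structure $\Gamma$ on $O(ak^2)$ nodes, with disjoint sets of nodes $J,E_1,\dots,E_k$, such that for all $T\subseteq[k]$,*

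$$J\cup E_T\in\Gamma\iff G_T\subseteq G_0 .$$

Section IV proves Theorem 2 and defines $\Gamma_N$. Section V proves the bound on linear schemes.

**Remark 1.**

1. Theorem 1 answers the question of [7] in the negative, with an exponential gap in place of a constant one.
2. The ideal scheme has a finite alphabet, zero error and zero leakage. Its alphabet is very large.
3. Sharing the secret additively within each minimal set gives $C_{\rm lin}(\Gamma)\ge2^{-N}$ for every $\Gamma$. Hence the exponent $1/2$ can at most be raised to $1$.

## IV. The Achievability Proof

We first define the access structure and reduce Theorem 2 to the existence of a code. Subsections B–E construct the code, and Subsection F supplies the group for Theorem 1.

### A. The Access Structure

Let $V=\{0,\dots,k\}$ and $K=k+1$. For $T\subseteq V$ define

$$f(T)=\log_p[G:G_T],\qquad u_t(T)=\min(t,|T|),\qquad w=\sum_{t=1}^Ku_t,\qquad h=Kf+w.$$

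The function $f$ is the entropy function, in base $p$, of the cosets of a uniform element of $G$. It is therefore nondecreasing and submodular. Adding an element to $T$ raises $w$ by $K-|T|$. Hence $h$ is strictly increasing, and

$$h(S)+h(T)>h(S\cup T)+h(S\cap T)\quad\text{if neither of }S,T\text{ contains the other.}\tag{1}$$

Take disjoint sets $E_i$ with $|E_i|=h(\{i\})+1$, and put $E=E_V$. Call $A\subseteq E$ *independent* if $|A\cap E_T|\le h(T)$ for all $T$. By a theorem of Edmonds [24], these sets form a matroid with rank function

$$\rho(A)=\min_{T\subseteq V}\big(h(T)+|A\setminus E_T|\big).\tag{2}$$

Its bases have $h(V)$ elements. Fix $n_0\in E_0$. The storage nodes are the $O(ak^2)$ elements of $E\setminus\{n_0\}$, and

$$\Gamma=\{A:\rho(A\cup\{n_0\})=\rho(A)\}.$$

Let $J$ consist of $K$ elements of $E_0\setminus\{n_0\}$, and let $T\subseteq[k]$. By (2), the rank of $J\cup E_T$ is $\min\{h(T)+K,\ h(T\cup\{0\})\}$. Adding $n_0$ replaces $K$ by $K+1$ in this formula. So $J\cup E_T\in\Gamma$ exactly when $h(T\cup\{0\})-h(T)\le K$. This difference equals $K-|T|$ if $G_T\subseteq G_0$, and $2K-|T|>K$ otherwise. This proves the equivalence in Theorem 2. Ideality will follow from the next statement.

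**Proposition 1.** *For some $Q\ge2$ there are a set $\mathcal C$ of size $Q^{h(V)}$ and maps $Y_n$, $n\in E$, from $\mathcal C$ to an alphabet of size $Q$, such that*

*(a) $Y_{E_T}$ takes at most $Q^{h(T)}$ values for every $T\subseteq V$;*

*(b) $Y_B$ is injective for every basis $B$.*

### B. Sources and Stages

**Definition 3.** A *$q$-source with profile $g$* is a set of size $q^{g(V)}$ with maps $X_i$, $i\in V$, such that $X_V$ is injective and the following holds. For every $T$ and $i\notin T$ there is a *hash* of $X_i$, with values in $\mathbb F_q^{\,g(T\cup\{i\})-g(T)}$, which together with $X_T$ determines $X_i$.

By induction, $X_T$ takes at most $q^{g(T)}$ values. A product of $q$-sources is a $q$-source, and the profiles add. Define

$$c(T)=\#\{U\subseteq V:U\cap T\ne\emptyset\},\qquad\lambda=\sum_{A\subseteq V}c(A),\qquad g=\lambda h-c .$$

**Lemma 1.** *The function $g$ is submodular, and it is the profile of a $q$-source for every sufficiently large power $q$ of $p$.*

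*Proof.* We treat the two parts of $g=\lambda Kf+(\lambda w-c)$ separately.

On $G/G_V$ put $X_i(\gamma G_V)=\gamma G_i$. Given $T$ and $i$, choose subgroups $G_i=P_0<P_1<\dots<P_t=G$, each of index $p$ in the next. Call $j$ *essential* if $P_j\cap G_T\ne P_{j-1}\cap G_T$. Each such step has index $p$, so there are $f(T\cup\{i\})-f(T)$ essential indices. Inside each coset of $P_j$, label the cosets of $P_{j-1}$ by $\mathbb F_p$. Let the hash of $\gamma G_i$ list the labels of $\gamma P_{j-1}$ for the essential $j$. If $\gamma^{-1}\gamma'\in G_T$ and the two hashes agree, downward induction on $j$ gives $\gamma^{-1}\gamma'\in P_j$ for all $j$. So $f$ is the profile of a $p$-source. Its $(\log_pq)$-th power is a $q$-source with profile $f$.

Let $\delta_A(T)$ be $1$ if $T=A$ and $0$ otherwise. Then

$$\lambda w-c=\sum_{A\ne\emptyset}c(A)\,(u_{|A|}-\delta_A)+\sum_{t=1}^K\Big(\lambda-\sum_{|A|=t}c(A)\Big)u_t ,$$

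with nonnegative integer coefficients. For large $q$, $u_t$ is the rank function of generic linear forms on $\mathbb F_q^t$. The function $u_{|A|}-\delta_A$ is obtained by choosing the forms indexed by $A$ generically inside a hyperplane of the dual space. Linear forms on the quotient by their common kernel form a $q$-source, with each hash being the form itself or empty. All the summands are submodular. ∎

A basis will be decoded in several steps of the following kind.

**Definition 4.** A *stage* is a triple $\sigma=(S,T,D)$ with $S\subsetneq T\subseteq V$ and $D\subseteq E_{T\setminus S}$, such that $|D|=h(T)-h(S)$ and

$$|D\cap E_U|<h(U)-h(S)\qquad\text{whenever }S\subsetneq U\subsetneq T .$$

We write $S_\sigma,T_\sigma,D_\sigma$ for its components and $\Sigma$ for the set of stages. Put $Z_\sigma=E_S\cup D$, and $\Delta_\sigma\phi=\phi(T)-\phi(S)$ for a set function $\phi$.

**Lemma 2.**

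*(a) For $i\in T_\sigma\setminus S_\sigma$, the set $D_\sigma$ contains some but not all of $E_i$.*

*(b) If $Z_\sigma\subseteq Z_\tau$ and $T_\sigma\not\subseteq S_\tau$, then $\sigma=\tau$.*

*(c) For every basis $B$ there is a chain $\emptyset=T_0\subsetneq\dots\subsetneq T_t=V$ such that each $(T_{j-1},T_j,B\cap E_{T_j\setminus T_{j-1}})$ is a stage.*

*Proof.* (a) We have $|D\cap E_i|\le h(S\cup\{i\})-h(S)<|E_i|$. Also $|D\setminus E_i|\le h(T\setminus\{i\})-h(S)<|D|$.

(b) Write $\sigma=(S,T,D)$ and $\tau=(S',T',D')$. By (a), $S\subseteq S'$ and $T\subseteq T'$. Since $D\setminus E_{S'}\subseteq D'$,

$$h(T\cup S')-h(S')\ge|D'\cap E_{T\cup S'}|\ge|D|-|D\cap E_{T\cap S'}|\ge h(T)-h(T\cap S')\ge h(T\cup S')-h(S').$$

So all four inequalities are equalities. The last one and (1) give $S'\subsetneq T$. The third then gives $S'=S$, the first gives $T=T'$, and the second gives $D=D'$.

(c) The sets $T$ with $|B\cap E_T|=h(T)$ include $\emptyset$ and $V$. By (1), any two of them are comparable. Consecutive members of this chain give stages. ∎

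**Lemma 3.** *For each stage $\sigma=(S,T,D)$ there is a rational vector $x=x^\sigma$, indexed by $T\setminus S$, with $x(T\setminus S)=\Delta_\sigma g$ and*

$$x(U\setminus S)+c(U)-c(S)\ge\lambda|D\cap E_U|+1/K\qquad(S\subsetneq U\subsetneq T).\tag{3}$$

*It has the following property whenever $L-1$ is a multiple of a suitable integer. For a block of $L-1$ copies of the source, there are hashes $\Psi_{\sigma,i}(X_i)\in\mathbb F_q^{(L-1)x_i}$, $i\in T\setminus S$, which together with $X_S$ determine $X_T$.*

*Proof.* Let $y_i$ be the sum of $1/|A\cap T|$ over all $A\subseteq V\setminus S$ that contain $i$. Put $x_i=\lambda|D\cap E_i|-y_i$. Then $y(T\setminus S)=\Delta_\sigma c$, so $x(T\setminus S)=\Delta_\sigma g$.

Let $S\subsetneq U\subsetneq T$. Each set $A$ counted by $c(U)-c(S)$ contributes at most $1$ to $y(U\setminus S)$, and $A=T\setminus S$ contributes at most $1-1/K$. This gives (3). Since $c\le\lambda$, we also have

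$$x(U\setminus S)\le\lambda\big(h(U)-h(S)-1\big)\le g(U)-g(S).$$

Thus $x$ lies in the base polytope of the submodular function $U\setminus S\mapsto g(U)-g(S)$. By [24], each vertex of this polytope lists the successive increments of $g$ along some ordering of $T\setminus S$. The hashes of Definition 3, taken in that order, realize the vertex on one copy of the source. Write $x$ as a rational convex combination of vertices, and divide the $L-1$ copies in the same proportions. ∎

Concatenating the hashes along one ordering also gives a *label* of a single copy. It is a function of $X_T$ with values in $\mathbb F_q^{\Delta_\sigma g}$, and together with $X_S$ it determines $X_T$.

### C. The Achievable Algorithm

Different stages need different hashes, but each node has room for only one. We store their sum and let each stage cancel the others.

**Example Part 1** *(two stages).* Place blocks on a square grid. At position $(t_1,t_2)$, store the first hash of block $(t_1+1,t_2)$ plus the second hash of block $(t_1,t_2+1)$. The first stage decodes in order of increasing $t_1$, so it already knows the block in the second term. The second stage decodes in order of increasing $t_2$. Each stage needs only the blocks on the boundary to get started. The checks below deliver those blocks, and the keys let them do so without wasting a symbol.

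#### 1) Initialization

*Checks.* Each stage $\sigma$ owns $\Delta_\sigma g$ checks. Let $\chi(U)$ be the number of checks whose owner $\tau$ has $T_\tau\subseteq U$. A check is *foreign* to $\sigma$ if its owner $\tau\ne\sigma$ has $T_\tau\subseteq T_\sigma$ and $T_\tau\not\subseteq S_\sigma$. There are $\Delta_\sigma\chi-\Delta_\sigma g$ such checks.

*Keys.* A key is a variable in $\mathbb F_q$ that is *visible* on a prescribed subset of $E$. Each stage $\sigma$ has $\Delta_\sigma\chi-\Delta_\sigma g$ *spare keys*, visible on $E\setminus Z_\sigma$. For each nonempty $A\subseteq V$ there are $a_A$ *ordinary keys*, visible on $E_A$. Let $\mu(U)$ be the number of keys visible somewhere on $E_U$. We choose the numbers $a_A$ so that

$$\mu=Lc+\chi ,\tag{4}$$

where $L$ is a large integer as in Lemma 3.

This choice is possible. By Möbius inversion, the indicator functions of $A\cap U\ne\emptyset$, for $A\ne\emptyset$, form a $\mathbb Z$-basis of the integer functions of $U$ that vanish at $\emptyset$. Their sum is $c$. So (4) has a solution $a_A=L+O(1)$, which is positive for large $L$. Throughout this section and Appendix A, $O(1)$ is independent of $L$.

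A key is *active* at $\sigma=(S,T,D)$ if it is visible somewhere on $E_T$ and nowhere on $E_S$, and is not a spare key of $\sigma$. By Lemma 2(a), the spare keys of $\sigma$ satisfy the first two conditions. So the number of active keys is

$$\Delta_\sigma\mu-(\Delta_\sigma\chi-\Delta_\sigma g)=L\Delta_\sigma c+\Delta_\sigma g.\tag{5}$$

*Layers and blocks.* Let $m$ be a multiple of $L-1$ with $(1+1/m)^{|\Sigma|}\le L/(L-1)$, and put $M=m^{|\Sigma|}$. The *layers* are the points of $\mathcal L=[m]^\Sigma$. The blocks are indexed by a set that contains $[m+1]^\Sigma$ and has $ML/(L-1)$ elements. Each block consists of $L-1$ copies of the source, so there are $ML$ copies in all.

Let $\mathbf e_\sigma$ be the unit vector in direction $\sigma$. The blocks outside $\mathcal L+\mathbf e_\sigma$ contain exactly $M$ copies. For each $\sigma$, assign one of these copies to each layer.

#### 2) Placement Phase

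The master node chooses all copies of the source, and a value $z_j^{\mathbf t}$ for each key $j$ and layer $\mathbf t$. Write $X_i^{\mathbf t}$ for the $i$-th variable of block $\mathbf t$. For $n\in E_i$ it computes

$$Y_n^{\mathbf t}=\sum_{\sigma:\,n\in D_\sigma}\mathbf H_{\sigma,n}\,\Psi_{\sigma,i}\big(X_i^{\mathbf t+\mathbf e_\sigma}\big)+\sum_{j\text{ visible on }n}\mathbf b_{n,j}\,z_j^{\mathbf t}\ \in\mathbb F_q^{\lambda L}.\tag{6}$$

The keys must satisfy the checks: for every $\sigma$ and $\mathbf t$,

$$\boldsymbol\Lambda_\sigma Y^{\mathbf t}_{Z_\sigma}=\text{the label of the copy that }\sigma\text{ assigns to }\mathbf t .\tag{7}$$

The matrices $\mathbf H_{\sigma,n},\boldsymbol\Lambda_\sigma$ and the vectors $\mathbf b_{n,j}$ are fixed in advance. The set $\mathcal C$ consists of all choices of copies and keys satisfying (7). We put $Y_n=(Y_n^{\mathbf t})_{\mathbf t\in\mathcal L}$ and $Q=q^{\lambda LM}$.

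We need three conditions on the coefficients.

- **(F1)** For each $\sigma$, the linear map in (6) from the hashes $\Psi_{\sigma,i}$ and the keys active at $\sigma$ to $Y^{\mathbf t}_{D_\sigma}$ is invertible. It is square by (5), since $(L-1)\Delta_\sigma g+L\Delta_\sigma c+\Delta_\sigma g=\lambda L|D_\sigma|$.
- **(F2)** For each $\sigma$, the square matrix of coefficients of its spare keys in its foreign checks is invertible.
- **(F3)** The $\chi(V)$ checks of a layer are linearly independent as linear forms in the keys.

#### 3) Retrieval Phase

The *data on $U$* consist of $X_U$ for every copy, together with all keys visible somewhere on $E_U$, in every layer. By (6), they determine $Y_{E_U}$.

Let $\sigma=(S,T,D)$ be a stage. A reader who knows the data on $S$ and sees $Y_D$ finds the data on $T$ in three steps.

*Step 1.* The reader knows $Y_{Z_\sigma}$ and evaluates the checks owned by $\sigma$. The labels give $X_T$ for every block outside $\mathcal L+\mathbf e_\sigma$.

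*Step 2.* The reader goes through the layers in order of increasing $t_\sigma$. For $\tau\ne\sigma$, block $\mathbf t+\mathbf e_\tau$ either lies outside $\mathcal L+\mathbf e_\sigma$ or was decoded from the earlier layer $\mathbf t+\mathbf e_\tau-\mathbf e_\sigma$. So on $D$, all terms of (6) with $\tau\ne\sigma$ are known. The keys visible on $E_S$ are known too, and the spare keys of $\sigma$ are not visible on $D$. By (F1), the reader obtains the active keys and the hashes $\Psi_{\sigma,i}$. By Lemma 3, these give $X_T$ for block $\mathbf t+\mathbf e_\sigma$.

*Step 3.* Only the spare keys of $\sigma$ are still missing. Each foreign check involves only the data on $T$, so (F2) determines these keys.

### D. Feasibility

**Lemma 4.** *If $L$ is large, then (F1)–(F3) can be satisfied over every sufficiently large field $\mathbb F_q$ of characteristic $p$.*

*Proof.* Treat all coefficients as indeterminates. It suffices to show that each condition follows from the nonvanishing of a nonzero polynomial over $\mathbb F_p$. The product of these finitely many polynomials is then nonzero at some point of any large $\mathbb F_q$. Condition (F1) is treated in Appendix A.

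For (F2), consider a check foreign to $\sigma$, with owner $\tau$. Lemma 2(b) gives an element of $Z_\tau\setminus Z_\sigma$. Choose one of its $\lambda L$ coordinates, using different coordinates for different checks. Let the check read only that coordinate, and let one spare key of $\sigma$ enter only that coordinate. This specializes the matrix to the identity.

For (F3), do the same with any element of $Z_\tau$ and with ordinary keys visible on all of $E$. There are $a_V\ge\chi(V)$ such keys. ∎

We fix $L$ first, and then choose $q$ large enough for Lemmas 1 and 4.

### E. Proof of Correctness and Privacy

We first prove Proposition 1. By (F3) and (4), every choice of the copies extends to exactly $q^{MLc(V)}$ choices of keys. So

$$|\mathcal C|=q^{ML(g(V)+c(V))}=Q^{h(V)}.$$

The variables $X_T$ of all copies take at most $q^{MLg(T)}$ values. Fix them. In each layer, the $\mu(T)$ keys visible on $E_T$ then satisfy $\chi(T)$ independent equations, which leaves $q^{Lc(T)}$ possibilities. So the data on $T$ take at most $Q^{h(T)}$ values, and (a) follows. For (b), apply the retrieval phase along the chain of Lemma 2(c). It ends with the data on $V$, which determine the element of $\mathcal C$. This proves Proposition 1.

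Now choose an element of $\mathcal C$ uniformly. By (b) and counting, $Y_B$ is uniform on all $Q^{|B|}$ tuples for every basis $B$. Hence $H(Y_A)\ge\rho(A)\log Q$ for every $A\subseteq E$. By (a) and (2), the reverse inequality holds as well. Take $W=Y_{n_0}$. Then

$$H(W\mid Y_A)=\big(\rho(A\cup\{n_0\})-\rho(A)\big)\log Q ,$$

which is $0$ for $A\in\Gamma$ and $H(W)$ for $A\notin\Gamma$. The secret and every share have entropy $\log Q$. This proves Theorem 2.

### F. The Group Behind Theorem 1

Let $\ell$ be large, and let $p$ be a prime with $2^\ell<p\le2^{\ell+1}$. Put

$$\nu=(3p-2)^\ell,\qquad d=(p-1)^\ell,\qquad\text{so that}\quad3^\ell\le\nu/d\le4^\ell .$$

We build bipartite graphs $\mathcal G_j$ whose two sides carry the signs $\varepsilon_v=\pm1$. The graph $\mathcal G_0$ is one vertex with sign $+1$. To obtain $\mathcal G_{j+1}$ from $\mathcal G_j$:

- Replace each vertex $v$ by $2p-1$ numbered *ports* with sign $\varepsilon_v$ and $p-1$ *absorbers* with sign $-\varepsilon_v$.
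- Join each port of $v$ to each absorber of $v$. These edges are *internal*.
- For each edge $uv$ of $\mathcal G_j$, join each port of $u$ to the port of $v$ with the same number. These edges *lie over* $uv$.

Then $\mathcal G_\ell$ has $\nu$ vertices, maximum degree at most $2p\ell$, and $\sum_v\varepsilon_v=p^\ell$.

Identify its vertices with $\mathbb Z_\nu$. Add *shift edges* from each $v$ to $2v$ and to $2v+1$, omitting loops. Call the resulting multigraph $\mathcal G$, and let $\partial v$ be the set of its edges at $v$.

Fix a prime $r$ with $20\cdot4^\ell p^4\le r\le40\cdot4^\ell p^4$, and let $\mathcal P=\mathbb F_r^2$. Let $R=\mathbb Z/p^{\ell+1}\mathbb Z$. The abelian $p$-group $G$ consists of all tuples $(s,\xi)$ where $s\in R$ and, for each vertex $v$ and each $\alpha\in\mathcal P$,

$$\xi_{v,\alpha}\in R^{\partial v},\qquad\sum_{e\in\partial v}\xi_{v,\alpha}(e)=\varepsilon_vs .$$

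Let $G_0$ be the kernel of $(s,\xi)\mapsto p^\ell s$. It has index $p$. The indices $i\in[k]$ are the triples $(e,\alpha,\beta)$, where $e=uv$ is an edge with a fixed orientation and $\alpha,\beta\in\mathcal P$. The subgroup $G_i$ is the kernel of

$$\phi_i(s,\xi)=\xi_{u,\alpha}(e)+\xi_{v,\beta}(e).$$

**Example Part 2** *(the smallest case).* Take $p=2$ and $\ell=1$, omit the shift edges, and use a single value of $\alpha$. The graph is a star with three leaves, and the $\phi_i$ are the three shares in the example of Section I.

Apply Theorem 2 with $a=\ell+1$. Since $k\le\nu2^{O(\ell)}$, the access structure $\Gamma$ has at most $2^{2\ell^2+O(\ell)}$ nodes. Given $N$, take the largest $\ell$ for which this bound is at most $N$. Then

$$d\ge2^{\ell^2}\ge\sqrt N/2^{O(\sqrt{\log N})}.\tag{8}$$

Add duplicates of one node to reach $N$ nodes. The resulting access structure $\Gamma_N$ is still ideal, and any scheme for it restricts to a scheme for $\Gamma$.

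The converse uses two families of sets. For $x\in\mathcal P^\nu$, let $T_x=\{(uv,x_u,x_v):uv\text{ an edge of }\mathcal G\}$. The $\phi_i$ with $i\in T_x$ add up to $\sum_v\varepsilon_vs=p^\ell s$, so

$$J\cup E_{T_x}\in\Gamma .\tag{9}$$

For $\gamma\in G$ with $s=1$, let $T'_\gamma=\{i:\phi_i(\gamma)=0\}$. Then $\gamma\in G_{T'_\gamma}\setminus G_0$, so

$$J\cup E_{T'_\gamma}\notin\Gamma .\tag{10}$$

## V. The Converse Proof

Fix a linear scheme for $\Gamma$ over a finite field $\mathbb F$. Let $m_0$ be the dimension of $W$, and let $m_i$ be the sum of the dimensions of the shares in $E_i$. We show that

$$\sum_{i\in[k]}m_i\ge2^{d-1}m_0 .\tag{11}$$

A *state* at $v$ is a vector $\zeta_v\in R^{\partial v}$ whose entries sum to $\varepsilon_v$. States *agree* on an edge $e=uv$ if $\zeta_u(e)+\zeta_v(e)=0$. They cannot agree on all edges, because $\sum_v\varepsilon_v\ne0$ in $R$. The next lemma, proved in Appendix B, says that no field detects this on $d$ vertices. A *marginal* of a function is obtained by summing over the remaining coordinates.

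**Lemma 5.** *There are sets $\mathcal Z_v$ of at most $p^4$ states and a function $P:\prod_v\mathcal Z_v\to\mathbb F$ with total sum $1$ and the following property. For every set $A$ of at most $d$ vertices, the marginal of $P$ on $A$ vanishes at each assignment that disagrees on an edge inside $A$.*

**A matrix of large rank.** For each $v$, give the states in $\mathcal Z_v$ distinct slopes in $\mathbb F_r$. Let $\mathbf R_\zeta$ be the $\mathcal P\times\mathcal P$ matrix over $\mathbb F$ whose $(\alpha,\beta)$ entry is $1$ if some line with the slope of $\zeta$ contains both points, and $0$ otherwise. Its columns are indicator vectors of lines. So the columns of all $\mathbf R_\zeta$, $\zeta\in\mathcal Z_v$, lie in one subspace $\mathcal U_v$ of dimension at most $\theta r^2$, where

$$\theta=\frac{p^4}r\le\frac{d-1}{10\nu}.$$

Define a matrix with rows and columns indexed by $\mathcal P^\nu$:

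$$\mathbf M=\sum_\zeta P(\zeta)\bigotimes_v(\mathbf I-\mathbf R_{\zeta_v}).$$

Let $\boldsymbol\Pi$ be the tensor product of the quotient maps by the subspaces $\mathcal U_v$. Since $P$ sums to $1$, we have $\boldsymbol\Pi\mathbf M=\boldsymbol\Pi$. Hence

$$\operatorname{rank}\mathbf M\ge(1-\theta)^\nu r^{2\nu}.\tag{12}$$

For an edge $e$, define $\mathbf M_e$ by the same sum, restricted to those $\zeta$ that disagree on $e$. Expand the tensor product according to the set $B$ of vertices at which $\mathbf R_{\zeta_v}$ is chosen. If $|B|\le d-2$, the term vanishes, by Lemma 5 applied to $B$ together with the two ends of $e$. Each remaining term has its columns in a tensor product with the factor $\mathcal U_v$ at $d-1$ of the vertices. Therefore

$$\operatorname{rank}\mathbf M_e\le\binom\nu{d-1}\theta^{d-1}r^{2\nu}.\tag{13}$$

**Using the scheme.** For each $v$ and $\alpha,\beta\in\mathcal P$, at most one $\zeta\in\mathcal Z_v$ makes the $(\alpha,\beta)$ entry of $\mathbf I-\mathbf R_\zeta$ nonzero. Call it $\zeta_v(\alpha,\beta)$, choosing any state if there is none. For $y\in\mathcal P^\nu$, define $\gamma(y)\in G$ by $s=1$ and $\xi_{v,\alpha}=\zeta_v(\alpha,y_v)$.

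Only the assignment $(\zeta_v(x_v,y_v))_v$ can contribute to $\mathbf M(x,y)$. If an index $i\in T_x\setminus T'_{\gamma(y)}$ has edge $e(i)$, this assignment disagrees on $e(i)$. So

$$\mathbf M(x,y)=\mathbf M_{e(i)}(x,y)\qquad\text{for }i\in T_x\setminus T'_{\gamma(y)}.\tag{14}$$

By (9), $W$ is a linear function of $Y_J$ and $Y_{E_{T_x}}$. Let $\mathbf A_{x,i}$ be the $m_0\times m_i$ coefficient matrix of $Y_{E_i}$ in this function, with $\mathbf A_{x,i}=0$ for $i\notin T_x$.

By (10) and privacy, every value of $W$ occurs together with zero shares on $J\cup E_{T'_{\gamma(y)}}$. Choose such a sharing linearly in $W$. It has $Y_{E_i}=\mathbf B_{y,i}W$, with $\mathbf B_{y,i}=0$ for $i\in T'_{\gamma(y)}$. Decoding this sharing gives $\sum_i\mathbf A_{x,i}\mathbf B_{y,i}=\mathbf I_{m_0}$. With (14),

$$\mathbf M(x,y)\,\mathbf I_{m_0}=\sum_{i\in[k]}\mathbf A_{x,i}\,\mathbf M_{e(i)}(x,y)\,\mathbf B_{y,i}\qquad\text{for all }x,y .$$

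Read this as an identity between block matrices indexed by $(x,y)$. The left side has rank $m_0\operatorname{rank}\mathbf M$. The $i$-th term on the right is $\mathbf M_{e(i)}\otimes\mathbf I_{m_i}$ multiplied on each side by a block diagonal matrix, so its rank is at most $m_i\operatorname{rank}\mathbf M_{e(i)}$. From (12) and (13),

$$\frac{\sum_im_i}{m_0}\ge\frac{(1-\theta)^\nu}{\binom\nu{d-1}\theta^{d-1}}\ge\frac{\mathrm e^{-(d-1)/5}}{(\mathrm e/10)^{d-1}}\ge2^{d-1}.$$

This is (11). Together with (8), it proves Theorem 1.

**Memory sharing.** Entropies add when independent schemes are run side by side. So the bound also holds for memory sharing among linear schemes over different fields.

## VI. Conclusion

When every user has one access set, linear codes achieve the capacity of distributed secret sharing [4]. With a general family of access sets, they can miss it by a factor $2^{N^{1/2-o(1)}}$, even though a finite code meets the counting bound exactly. Two questions remain. The square root comes from the strict inequality (1), which costs about $k$ nodes for each of the $k$ subgroups, and we do not know whether a gap of $2^{\Omega(N)}$ is possible. We also do not know whether an exponential gap can occur for an ideal scheme with a short secret.

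## Appendix A: Proof of Condition (F1)

Fix $\sigma=(S,T,D)$. The matrix in (F1) has $\lambda L$ rows for each element of $D$. Its columns are the hash symbols and the active keys, and we regard a symbol of $\Psi_{\sigma,i}$ as visible on $D\cap E_i$. An entry is its own indeterminate if the column is visible on the element of that row, and is zero otherwise. By Hall's marriage theorem, the determinant is a nonzero polynomial provided that, for every nonempty $D'\subseteq D$, at least $\lambda L|D'|$ columns are visible somewhere on $D'$.

Suppose first that $D'=D$. By Lemma 2(a), every hash symbol and every active ordinary key is visible on $D$. An active spare key belongs to a stage $\tau\ne\sigma$ with $S\subseteq S_\tau$ and $T\not\subseteq S_\tau$. By Lemma 2(b), $Z_\sigma\not\subseteq Z_\tau$. Since $E_S\subseteq Z_\tau$, this means $D\not\subseteq Z_\tau$, so the key is visible on $D$. Hence all $\lambda L|D|$ columns are visible.

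Now let $D'\ne D$, and put $U=S\cup\{i:D'\cap E_i\ne\emptyset\}$. The hash symbols and active ordinary keys visible on $D'$ number at least

$$L\big(x^\sigma(U\setminus S)+c(U)-c(S)\big)-O(1).$$

If $U\ne T$, the bracket is at least $\lambda|D'|+1/K$ by (3). If $U=T$, it equals $\lambda|D|\ge\lambda|D'|+1$. In both cases the count is at least $\lambda L|D'|$ for large $L$. ∎

## Appendix B: Proof of Lemma 5

It suffices to find functions $P_A:\prod_{v\in A}\mathcal Z_v\to\mathbb F$, for $|A|\le d$, with three properties:

- $P_\emptyset=1$;
- $P_B$ is the marginal of $P_A$ whenever $B\subseteq A$;
- $P_A$ vanishes at each assignment that disagrees on an edge inside $A$.

Indeed, fix a default state at each vertex. Let $\bar P_B$ be the function of full assignments that equals $P_B$ when all states outside $B$ are the default ones, and is zero otherwise. Put $\hat P_A=\sum_{B\subseteq A}(-1)^{|A\setminus B|}\bar P_B$. Summing $\hat P_A$ over any one coordinate in $A$ gives zero. By Möbius inversion, $P=\sum_{|A|\le d}\hat P_A$ has the marginals $P_A$.

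### 1) Characteristic different from $p$

Here only the shift edges are used. We claim that deleting any set $A$ of at most $d$ vertices leaves a component with more than $\nu/2$ vertices.

Let $t=\lceil\log\nu\rceil$, and consider all walks with $t$ steps of the form $v\to2v$ or $v\to2v+1$. Every ordered pair of vertices is joined by such a walk. All in-degrees and out-degrees equal two, so each vertex lies on at most $(t+1)2^t<2(t+1)\nu$ of the walks. For large $\ell$ we have $4(t+1)\le3^\ell\le\nu/d$. Hence $A$ meets fewer than $\nu^2/2$ walks, and more than half of all ordered pairs remain connected. This proves the claim.

A *flow* assigns a vector in $R^{\partial v}$ to each vertex so that the two values on each edge sum to zero, and all values off the shift edges are zero. Its *outflow* at $v$ is the sum of the entries at $v$. The shift edges connect the graph, so there is a flow $\zeta^0$ with outflow $\varepsilon_v$ at each $v\ne0$. Its outflow at $0$ is then $\varepsilon_0-p^\ell$.

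For a vertex $o$, let $\Phi_o$ be the set of flows that are congruent to $\zeta^0$ modulo $p^\ell$ and have outflow $\varepsilon_v$ at each $v\ne o$. Pushing $p^\ell$ units along a path from $o$ to $o'$ is a bijection from $\Phi_o$ to $\Phi_{o'}$. Each $\Phi_o$ is a coset in a $p$-group, so its size is invertible in $\mathbb F$. A vertex has at most four shift edges, so at most $p^4$ states occur at it.

Let $P_A$ be the distribution on $A$ of a uniform element of $\Phi_o$, where $o$ lies in the large component left by $A$. It does not depend on $o$, because two choices are joined by a path that avoids $A$. If $B\subseteq A$, the large component for $A$ lies inside the large component for $B$. So the marginals are consistent, and the other two properties are immediate.

### 2) Characteristic $p$

Here only $\mathcal G_\ell$ is used. Following [22], a *design of degree $b$* on a graph is a function $\mathsf D$ from matchings with at most $b$ edges to $\mathbb F_p$, with $\mathsf D(\emptyset)=1$, such that

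$$\sum_{e\ni v}\mathsf D(F\cup\{e\})=\mathsf D(F)\tag{15}$$

whenever $|F|<b$ and $F$ does not cover $v$. The sum runs over those $e$ for which $F\cup\{e\}$ is a matching.

Suppose $\mathcal G_\ell$ has a design of degree at least $d$. Let $\mathcal Z_v$ consist of the vectors equal to $\varepsilon_v$ on one edge of $\mathcal G_\ell$ at $v$ and zero elsewhere. There are at most $2p\ell\le p^4$ of them. An assignment on $A$ selects a set $F$ of edges. Let $P_A$ equal $\mathsf D(F)$ if $F$ is a matching, and $0$ otherwise. If $F$ is a matching, the states agree, since adjacent vertices of $\mathcal G_\ell$ have opposite signs. The marginals are consistent. A new vertex that is already covered by $F$ must select its edge in $F$, and an uncovered one is handled by (15).

It remains to construct the design. The graph $\mathcal G_1$ is complete bipartite, with sides of sizes $2p-1$ and $p-1$. These sizes are congruent modulo $p$, so

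$$\mathsf D(F)=\frac{(p-1-|F|)!}{(p-1)!}$$

is a design of degree $p-1$. We show that a design $\mathsf D$ of degree $b$ on $\mathcal G_j$ gives one of degree $pb-1\ge(p-1)b$ on $\mathcal G_{j+1}$. Induction then gives degree at least $d$ on $\mathcal G_\ell$.

Consider functions of a variable matching $X$ of $\mathcal G_j$, not necessarily perfect. The indicators $[F\subseteq X]$, over all matchings $F$, form a basis of these functions. A function has *degree at most $t$* if it is a combination of indicators with $|F|\le t$. Extend $\mathsf D$ linearly to functions of degree at most $b$. We use one observation.

> $(\ast)$ If $\Theta$ has degree less than $b$ and vanishes on every matching that covers $v$, then $\mathsf D(\Theta)=0$.

To see this, multiply the expansion of $\Theta$ by $1-\sum_{e\ni v}[e\in X]$. This leaves $\Theta$ unchanged, and each resulting term is either zero or is annihilated by (15).

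Let $F'$ be a matching of $\mathcal G_{j+1}$, and let $n_v$ be the number of its internal edges at $v$. For an edge $e=uv$ of $\mathcal G_j$, let $\alpha_e$ be the number of port numbers used by internal edges of $F'$ at $u$ or $v$. Let $\beta_e$ be the number of edges of $F'$ lying over $e$. Define, in $\mathbb F_p$,

$$\kappa_v=\frac{(p-1-n_v)!}{(p-1)!},\qquad\pi_e=\binom{2p-1-\alpha_e-\beta_e}{p-1-\alpha_e},$$

$$\Theta_{F'}(X)=\prod_v\kappa_v\prod_{e\in X}\pi_e\prod_{e\notin X}[\beta_e=0].$$

These quantities have a counting interpretation. Consider the subgraph formed by the internal edges at $u$ and $v$ and the edges over $e$. A perfect matching of it sends the absorbers of $u$ and of $v$ to the same set of $p-1$ port numbers. There are $\binom{2p-1}{p-1}(p-1)!^2$ such matchings, and $\binom{2p-1}{p-1}\equiv1\pmod p$. So $\kappa_u\kappa_v\pi_e$ is the probability, read modulo $p$, that a uniform perfect matching of this subgraph contains all edges of $F'$ in it.

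If $\alpha_e+\beta_e<p$, Lucas' theorem gives

$$\pi_e=\binom{p-1-\alpha_e-\beta_e}{p-1-\alpha_e}=[\beta_e=0],$$

so the factor of $e$ in $\Theta_{F'}$ does not depend on $X$. Every other edge $e$ accounts for at least $p$ edges of $F'$, and disjoint edges account for different ones. Hence $\Theta_{F'}$ has degree at most $|F'|/p$. For $|F'|\le pb-1$ we may therefore define $\mathsf D'(F')=\mathsf D(\Theta_{F'})$. Since $\Theta_\emptyset=1$, we have $\mathsf D'(\emptyset)=1$.

Finally, let $|F'|<pb-1$, and let $v'$ be an uncovered port or absorber of $v$. The function

$$\Theta=\sum_{e'\ni v'}\Theta_{F'\cup\{e'\}}-\Theta_{F'}$$

has degree less than $b$. Let $X$ contain an edge $e=uv$. If $F'$ has an edge over some edge outside $X$, every term of $\Theta(X)$ is zero. Otherwise only the edges $e'$ in the subgraph of $e$ contribute, and they change only the factor $\kappa_u\kappa_v\pi_e$. A perfect matching of that subgraph covers $v'$ exactly once, so the probabilities add up and $\Theta(X)=0$. By $(\ast)$, $\mathsf D(\Theta)=0$, which is (15) for $\mathsf D'$. ∎
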